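\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.3in]{geometry}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{ques}[thm]{Question}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\HH}{\mathbf H}
\newcommand{\T}{\mathcal T}
\newcommand{\E}{\mathcal E}
\newcommand{\M}{\mathcal M}
\newcommand{\la}{\lambda}
\newcommand{\p}{\partial}
\DeclareMathOperator{\Fix}{Fix}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\Isom}{Isom}

\title{Smooth rigidity at infinity for right-angled Coxeter groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

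\begin{document}

\begin{abstract}
We prove that the reflection group of a compact right-angled polytope in $\HH^{n+1}$, $n\ge 2$, has a globally rigid action on the sphere at infinity. Every smooth action that is topologically conjugate to it is smoothly conjugate to it, and so is every action in its connected component in the space of smooth actions. This extends to these lattices a theorem of Ghys on Fuchsian groups. More generally, a hyperbolic right-angled Coxeter group that acts smoothly and effectively on its Gromov boundary, a manifold of dimension at least two, is a real hyperbolic lattice. We deduce that there is a hyperbolic group with boundary $S^3$ whose boundary action cannot be smoothed. No expansion or pinching hypothesis is placed on the derivatives of the action.
\end{abstract}
\maketitle

\section{Introduction}

A theorem of Ghys \cite{Gh} states that a smooth action of a closed surface group on the circle with maximal Euler number is smoothly conjugate to the action of a Fuchsian group. This theorem is global in two senses. It applies to every smooth action that is topologically conjugate to a Fuchsian action, and it applies to every deformation of a Fuchsian action, however large.

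For lattices of higher rank, boundary actions are known to be locally rigid by work of Kanai \cite{Ka} and Katok and Spatzier \cite{KS}, and global results have been obtained by Brown, Rodriguez Hertz and Wang \cite{BRW}. Much less is known in rank one when the boundary has dimension at least two, a case studied by Yue \cite{Yu}. Sullivan \cite{Su} showed that $C^1$-small perturbations of the boundary action of a cocompact hyperbolic lattice are topologically conjugate to it. If a topologically conjugate action is uniformly quasiconformal, then Tukia's theorem \cite{Tu} supplies an invariant conformal structure. For a general smooth action, however, there is no a priori bound on quasiconformal distortion. The natural extension of Ghys's theorem is the following.

\begin{ques}\label{main question}
Let $\Gamma$ be a hyperbolic group acting effectively on its Gromov boundary, and suppose that $\p\Gamma$ is a closed manifold of dimension $n\ge2$. If $\Gamma$ acts smoothly for some smooth structure on $\p\Gamma$, must the action be smoothly conjugate to the boundary action of a rank one lattice?
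\end{ques}

Throughout the paper, smooth means $C^\infty$. To our knowledge the answer was not known for any lattice $\Gamma$. Our main theorem answers the question for all right-angled Coxeter groups.

\begin{thm}\label{main}
Let $W$ be a hyperbolic right-angled Coxeter group acting effectively on $\p W$, and suppose that $\p W$ is a closed manifold of dimension $n\ge2$. Suppose that $W$ acts smoothly for some smooth structure on $\p W$. Then there is a diffeomorphism $\p W\to S^n$ that conjugates $W$ to a group of M\"obius transformations. In particular $W$ is a cocompact lattice in $\Isom(\HH^{n+1})$.
\end{thm}

We call the reflection group of a compact right-angled polytope in $\HH^{n+1}$ a \emph{right-angled lattice}.

\begin{cor}\label{lattice}
Let $\Gamma<\Isom(\HH^{n+1})$, $n\ge2$, be a lattice containing a right-angled lattice. Then any homeomorphism that conjugates the action of $\Gamma$ on $S^n$ to a smooth action on a manifold is a smooth diffeomorphism.
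\end{cor}

The second global aspect of Ghys's theorem also persists. We give $\Hom(W,\Diff^\infty(S^n))$ the topology of $C^\infty$ convergence on generators.

\begin{thm}\label{component}
Let $W<\Isom(\HH^{n+1})$, $n\ge2$, be a right-angled lattice. Then the smooth conjugacy class of its boundary action is both open and closed in $\Hom(W,\Diff^\infty(S^n))$.
\end{thm}

Since Theorem \ref{main} does not assume that $W$ is a lattice, it also obstructs smoothing.

\begin{cor}\label{nonsmoothable}
There is a hyperbolic right-angled Coxeter group with boundary $S^3$ whose boundary action is not topologically conjugate to a smooth action.
\end{cor}

We point out the limits of these results. Groups as in Theorem \ref{main} exist only for $n=2$ and $n=3$ \cite{JS}. There are infinitely many right-angled lattices in each case, beginning with the groups of the dodecahedron and the $120$-cell. Our proof uses torsion in an essential way. It does not settle Question \ref{main question} in general, even for torsion-free subgroups of finite index in $W$.

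The role of torsion is to produce smooth invariant circles, which arise as fixed sets of finite subgroups. We make no attempt to control the derivative of the action away from these circles. On each circle Ghys's theorem applies. We show that the germ of the action of its stabilizer along the circle is determined by a single quadratic form, and that this germ determines the action of the stabilizer on the entire sphere. We then match the resulting conformal structures where the circles cross.

Several ingredients have antecedents. The method of Sections \ref{sec:cocycles} and \ref{sec:conjugacy}, which builds a linearization from each point at infinity and studies its dependence on that point, is modeled on Ghys's work \cite{Gh}. Lemma \ref{cocycle} is a form of a computation of Matsumoto and Mitsumatsu \cite{MM}, of which we include a short proof. Passing from a germ to a global conjugacy is also a step in the work of Burslem and Wilkinson \cite{BW} and Asaoka \cite{As} on actions of solvable groups.

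Section \ref{sec:prelim} collects background and introduces the model actions. In Section \ref{sec:core} we state a core theorem and deduce from it Theorems \ref{main} and \ref{component} and Corollary \ref{lattice}. Sections \ref{sec:cocycles} through \ref{sec:gluing} prove the core theorem. Section \ref{sec:example} contains the example for Corollary \ref{nonsmoothable}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Right-angled Coxeter groups}\label{coxeter}
Our reference is \cite{Da}. A finite flag complex $L$ determines a right-angled Coxeter group $W$. Its generators are the vertices of $L$, each has order two, and two generators commute when they are adjacent. For a set $T$ of vertices we write $W_T$ for the subgroup that they generate. The group $W$ is hyperbolic if and only if $L$ has no induced $4$-cycle.

Suppose that $W$ is hyperbolic and acts effectively on $\p W$, and that $\p W$ is a closed $n$-manifold, $n\ge2$. We keep these assumptions on $W$ through Section \ref{sec:gluing}. Then $\p W$ is a topological sphere \cite[Theorem 4.4]{KB}, so $W$ is a virtual Poincar\'e duality group of dimension $n+1$ \cite{BM}. Hence $L$ is a homology $n$-manifold with the homology of $S^n$ \cite[Section 10.9]{Da}.

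Let $\T$ be the set of simplices of $L$ with $n-1$ vertices, and $\E$ the set of those with $n$ vertices. For a right-angled lattice they correspond to the $2$-dimensional faces and the edges of the polytope. We will use the following consequences.
\begin{enumerate}
\item[(a)] Every simplex lies in a simplex with $n+1$ vertices.
\item[(b)] The link of $T\in\T$ is a cycle of length at least $5$. Its vertices generate a right-angled polygon group $H_T$, and the centralizer of $W_T$ is $W_T\times H_T$.
\item[(c)] The link of $E\in\E$ consists of two nonadjacent vertices. We write $\gamma_E$ for their product, in either order. It has infinite order and lies in $H_T$ for every $T\in \T$ contained in $E$.
\item[(d)] Any two elements of $\T$ are joined by a chain in $\T$ whose consecutive terms lie in a common element of $\E$.
\end{enumerate}

\subsection{Circle actions}
Let $G=O^+(2,1)=\Isom(\HH^2)$ act on the unit circle $C$. We use the angular coordinate on $C$, and $|x-y|$ denotes chordal distance. Ghys's theorem is the following.

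\begin{thm}[\cite{Gh}]\label{ghys}
Let $\Pi$ be the fundamental group of a closed orientable surface of genus $g\ge2$. A smooth orientation-preserving action of $\Pi$ on a circle with Euler number $\pm(2g-2)$ is smoothly conjugate to the action given by a faithful, discrete, cocompact representation $\Pi\to G$.
\end{thm}

The commutator subgroup $\Pi_T$ of $H_T$ is such a surface group, and has finite index. We call a smooth action of $H_T$ on a circle \emph{maximal} if its restriction to $\Pi_T$ has Euler number $\pm(2g-2)$.

After the conjugacy of Theorem \ref{ghys}, all of $H_T$ acts by elements of $G$. Indeed, the Schwarzian derivative of an element of $H_T$ is a continuous $\Pi_T$-invariant quadratic differential, so it vanishes on the dense set of fixed points of hyperbolic elements. As $H_T$ has no nontrivial finite normal subgroup, we may regard it as a cocompact lattice in $G$. Its generators have infinite centralizers and therefore act as reflections.

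\subsection{Linearization}\label{linearization}
Let $f$ be a diffeomorphism of a manifold $N$ with a fixed point $p$ at which $D_pf=\la I$, $0<\la<1$. There is a unique diffeomorphism $\kappa_p$ from the basin of $p$ onto $T_pN$ such that $\kappa_p\circ f=\la\kappa_p$ and $D_p\kappa_p=I$ \cite{St}. In a chart centered at $p$ it is given by
\[
\kappa_p=\lim_{j\to\infty}\la^{-j}f^j.
\]
The convergence is exponential in every $C^r$ norm on compact subsets of the basin, locally uniformly among such maps $f$. Thus $\kappa_p$ depends continuously on $f$ in the $C^\infty$ topology on compact sets. We will often use the fact that a smooth map of $\R^n$ commuting with $\la I$ is linear. For instance, $\kappa_p$ linearizes every diffeomorphism that fixes $p$ and commutes with $f$.

\subsection{Rays}\label{rays}
Let $H<G$ be a cocompact lattice and let $o$ be the center of the disc model of $\HH^2$. Choose $D$ so that every point lies within distance $D$ of the orbit $Ho$, and set
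\[
\Sigma=\{h\in H: d(o,ho)\le 2D+1\}.
\]
A \emph{ray to $y\in C$} is a sequence $h_0=1,h_1,h_2,\dots$ in $H$ such that $h_j^{-1}o$ lies within $D$ of the point at distance $j$ from $o$ on $[o,y)$. Note that $h_{j+1}h_j^{-1}\in\Sigma$. We have $|h'(x)|=(1-|w|^2)/|x-w|^2$ with $w=h^{-1}o$. Together with elementary hyperbolic geometry this gives the following.
\begin{enumerate}
\item[(R1)] For each $r>0$, on the set $|x-y|\ge r$ the quantity $|h_j'(x)|$ is uniformly comparable to $e^{-j}$, and each higher derivative of $h_j$ is $O(e^{-j})$.
\item[(R2)] There is a finite set $\Sigma'\supset\Sigma$ such that, if $(h_j)$ and $(\tilde h_j)$ are rays to $y$ and $\tilde y$ with $|y-\tilde y|\le e^{-m}$, then $\tilde h_mh_m^{-1}\in\Sigma'$.
\end{enumerate}
A sequence $(g_j)$ in $H$ is \emph{conical at $y$} if $g_j^{-1}o$ tends to $y$ within bounded distance of $[o,y)$. In that case $g_j=f_jh_{m_j}$, where $m_j\to\infty$ and the $f_j$ lie in a finite set. If $(h_j)$ is a ray to $gy$, then $(h_jg)$ is conical at $y$. The positive powers of a hyperbolic element are conical at its repelling point.

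\subsection{The model actions}\label{models}
Let $\langle\,,\rangle$ be the Lorentz form on $\R^{2,1}$, of signature $(-,+,+)$. We view $\HH^2$ as the future unit hyperboloid, with $o=(1,0,0)$. For a quadratic form $Q(t)=\sum q_kt_k^2$ on $\R^{n-1}$, possibly degenerate, define
\[
\M_Q=\{(S,t)\in\R^{2,1}\times\R^{n-1}:\ \langle S,S\rangle+Q(t)=0,\ \ S\text{ not in the closed past cone}\}/\R_{>0}.
\]
This is a smooth $n$-manifold. The group $G$ acts on $S$, and $F=(\Z/2)^{n-1}$ acts by changing the signs of the $t_k$. We denote this action of $G\times F$ by $\rho_Q$. The fixed set $\{t=0\}$ of $F$ is the circle $C$. If $Q$ is positive definite, then $\M_Q$ is the round sphere $S^n$ and $\rho_Q$ is an action by M\"obius transformations.

Near $C$ we use coordinates $(x,t)$, obtained by normalizing $S=(\sqrt{1+Q(t)},e^{ix})$.

\begin{lem}\label{model jet}
For $g\in G$ we have
\[
\rho_Q(g)(x,t)=\Big(gx-\tfrac12 g''(x)\,Q(t),\ |g'(x)|\,t\Big)+O(|t|^3).
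\]
\end{lem}

\begin{proof}
Write $go=(v_0,v)$ and $w=e^{i\,gx}$. We have $g(1,e^{ix})=|g'(x)|^{-1}(1,w)$. Pairing this with $go$ gives $|g'|=v_0-v\cdot w$, and differentiating gives $|g'|'=-(v\cdot iw)\,g'$. Equivalently, $|g'|(v\cdot iw)=-g''$. Since $S=(1,e^{ix})+\frac12Q(t)\,o+O(|t|^4)$, the spatial part of $gS$ is
\[
|g'|^{-1}w+\tfrac12Q(t)v+O(|t|^4).
\]
Its argument is $gx+\frac12Q(t)|g'|(v\cdot iw)+O(|t|^4)$ and its length is $|g'|^{-1}+O(|t|^2)$. Dividing $(gS,t)$ by this length gives the formula.
\end{proof}

Let $\gamma\in G$ be an orientation-preserving hyperbolic element with attracting point $p$, repelling point $q$, and multiplier $\la<1$ at $p$. Write $S=\xi e_p+\eta e_q+\zeta e$, where $e_p,e_q$ are future null vectors over $p,q$ with $\langle e_p,e_q\rangle=-\frac12$, and $e$ is a unit vector orthogonal to both. The equation of $\M_Q$ becomes $\xi\eta=\zeta^2+Q(t)$, and $\gamma$ acts by $(\xi,\eta,\zeta)\mapsto(\la^{-1}\xi,\la\eta,\zeta)$. Hence $(\zeta,t)/\xi$ on $\{\xi>0\}$ and $(\zeta,t)/\eta$ on $\{\eta>0\}$ are the linearizing charts for $\gamma$ at $p$ and for $\gamma^{-1}$ at $q$. The transition between these charts is
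\begin{equation}\label{inversion}
(\zeta,t)\longmapsto\frac{(\zeta,t)}{\zeta^2+Q(t)}\qquad\text{on }\{\zeta^2+Q(t)>0\}.
\end{equation}

\section{The core theorem}\label{sec:core}

\subsection{Statement}
Let $\rho$ be a smooth action of $W$ on a connected $n$-manifold $N$. Recall that the fixed set of a finite group of diffeomorphisms is a smooth submanifold.

\begin{defn}
The action $\rho$ is \emph{maximal} if for every $T\in\T$ the set $C_T=\Fix(W_T)$ is a circle on which the action of $H_T$ is maximal.
\end{defn}

Suppose that $\rho$ is maximal, and let $E\in\E$ and $k\in E$. On the circle $C_{E\setminus k}$ the generator $k$ acts as a reflection, and $\gamma_E$ acts as a translation along its mirror. Thus $\Fix(W_E)$ consists of two points $p_E,q_E$, through which all $n$ circles $C_{E\setminus k}$ pass. At either point let $\ell_k$ be the tangent line of $C_{E\setminus k}$. The generator $k$ acts on $\ell_k$ by $-1$, and the other elements of $E$ act on it by $+1$. These characters of $W_E$ are distinct, so the tangent space of $N$ is $\bigoplus_{k\in E}\ell_k$. The derivative of $\rho(\gamma_E)$ at $p_E$ multiplies $\ell_k$ by a positive number $\la_{E,k}\ne1$, and the corresponding multiplier at $q_E$ is $\la_{E,k}^{-1}$.

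\begin{defn}
A maximal action is \emph{polarized} if for every $E\in\E$ the numbers $\la_{E,k}$, $k\in E$, lie on the same side of $1$. We then label the fixed points so that $p_E$ is attracting.
\end{defn}

\begin{thm}\label{core}
Let $\rho$ be a maximal polarized action of $W$ on a connected $n$-manifold $N$.
\begin{enumerate}
\item For each $E\in\E$, the derivatives of $\rho(\gamma_E)$ at $p_E$ and $q_E$ are scalar.
\item For each $T\in\T$ there are a diagonal quadratic form $Q_T$ and an $(H_T\times W_T)$-equivariant local diffeomorphism $\Phi_T:\M_{Q_T}\to N$. It maps $C$ bijectively to $C_T$, and $\Phi_T^{-1}(C_T)=C$.
\item Let $\Psi_E=\kappa_{q_E}\circ\kappa_{p_E}^{-1}$ be the transition between the linearizing charts of $\rho(\gamma_E)^{\pm1}$, and let $T\in\T$ be contained in $E$. There are linear coordinates on $T_{p_E}N$ and $T_{q_E}N$, with axes the lines $\ell_k$ and with $\zeta$-axis tangent to $C_T$, in which $\Psi_E$ restricts to the map \eqref{inversion} with $Q=Q_T$.
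\item Every $Q_T$ is nondegenerate.
\item If every $Q_T$ is positive definite, then every $\Phi_T$ is a diffeomorphism that conjugates $\rho$ to a M\"obius action of $W$ on $\M_{Q_T}=S^n$.
\end{enumerate}
\end{thm}

\subsection{Boundary actions}

\begin{proof}[Proof of Theorem \ref{main}]
In a hyperbolic group, the fixed set at infinity of a finite subgroup is the limit set of its centralizer. The subgroup $H_T$ is quasiconvex, so $\Fix(W_T)$ is equivariantly homeomorphic to the circle $\p H_T$. The Euler number is a topological invariant, hence the action $\rho$ of $W$ on $N=\p W$ is maximal. It is polarized because $\gamma_E$ has north-south dynamics on $\p W$. By Theorem \ref{core}(5) it remains to show that each $Q_T$ is positive definite.

Suppose that $Q_T(t)\le0$ for some $t\ne0$. Choose $z=[S,t]\in\M_{Q_T}$. The vector $S$ is null or spacelike, so its stabilizer in $G$ contains a sequence $u_j\to\infty$. As $H_T$ is cocompact, after passing to a subsequence there are $h_j\in H_T$ with $h_ju_j\to g\in G$. Then $h_j\to\infty$, and
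\[
\rho(h_j)\Phi_T(z)=\Phi_T(h_ju_jz)\longrightarrow\Phi_T(gz).
\]
Neither $\Phi_T(z)$ nor $\Phi_T(gz)$ lies on $C_T$. This contradicts the fact that $H_T$ acts properly discontinuously on the complement of its limit set.

Thus $W$ is conjugated to a M\"obius group. It acts properly and cocompactly on distinct triples in $S^n$, so it is a cocompact lattice.
\end{proof}

\begin{proof}[Proof of Corollary \ref{lattice}]
Let $f:S^n\to N$ be the conjugacy, and let $W<\Gamma$ be a right-angled lattice. Theorem \ref{main} gives a diffeomorphism $g:N\to S^n$ such that $g\circ f$ conjugates $W$ to a cocompact lattice. By Mostow rigidity \cite{Mo}, $g\circ f$ is M\"obius. Hence $f$ is a diffeomorphism.
\end{proof}

\subsection{Deformations}

\begin{proof}[Proof of Theorem \ref{component}]
Two sufficiently close smooth actions of a finite group on a closed manifold are conjugate by a diffeomorphism close to the identity \cite{GK}. So the diffeomorphism type of $\Fix(W_T)$ is locally constant in $\rho$. When this set is a circle, the Euler number of $\Pi_T$ on it is locally constant up to sign. Therefore the maximal actions form an open and closed subset of $\Hom(W,\Diff^\infty(S^n))$.

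On this subset the points of $\Fix(W_E)$, the lines $\ell_k$, and the multipliers $\la_{E,k}$ vary continuously. The multipliers never equal $1$, so the polarized actions form an open and closed subset as well.

Fix $T\subset E$. Near a given polarized action, choose unit vectors along the lines $\ell_k$ continuously in $\rho$, and use them to define coordinates $(\zeta,t)$. Let $\psi$ be the $\zeta$-component of $\Psi_E$. By Section \ref{linearization}, $\psi$ varies continuously with $\rho$ in the $C^\infty$ topology near $(1,0)$. By Theorem \ref{core}(3), for small $t$ we have
\[
\frac{\psi(1,0)}{\psi(1,t)}=1+\sum_k q_k't_k^2,
\]
where each $q_k'$ is a positive multiple of the corresponding coefficient of $Q_T$. The $q_k'$ are therefore continuous in $\rho$, and by Theorem \ref{core}(4) they never vanish. It follows that the set $\mathcal X$ of maximal polarized actions for which all $Q_T$ are positive definite is open and closed. By the proof of Theorem \ref{main}, it contains every smooth conjugate of the boundary action.

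For $\rho\in\mathcal X$, compose $\kappa_{p_E}$ with the linear map that takes $\zeta^2+\sum q_k't_k^2$ to the standard Euclidean form. By Theorem \ref{core}(5) this chart is a stereographic projection for an invariant round structure. It conjugates $\rho$ to a representation $\bar\rho:W\to\Isom(\HH^{n+1})$. A M\"obius map is determined continuously by its restriction to an open set, so $\bar\rho$ locally depends continuously on $\rho$.

The conjugacy class of the inclusion of $W$ is open in $\Hom(W,\Isom(\HH^{n+1}))$ by Weil's local rigidity theorem \cite{We}. It is closed because the maximal displacement of the generators is a proper function on $\HH^{n+1}$. By Mostow rigidity, $\rho$ is smoothly conjugate to the boundary action if and only if $\bar\rho$ lies in this class. This condition is therefore open and closed in $\mathcal X$.
\end{proof}

\section{Cocycles over Fuchsian groups}\label{sec:cocycles}

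A \emph{cocycle} with values in smooth functions or smooth $1$-forms on $C$ is a map $\beta$ on $H$ such that $\beta(gh)=h^*\beta(g)+\beta(h)$.

\begin{lem}\label{cocycle}
Let $H<G$ be a cocompact lattice generated by reflections.
\begin{enumerate}
\item For every cocycle $\beta$ of $1$-forms there are $c\in\R$ and a smooth $1$-form $u$ such that
$\beta(h)=c\,d\log|h'|+u-h^*u$.
\item For every cocycle $b$ of functions there are $\alpha\in\R$ and a smooth function $f$ such that
$b(h)=\alpha\log|h'|+f-f\circ h$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $(h_j)$ be a ray to $y$. For $g$ in a finite subset of $H$, (R1) gives
\[
\beta(gh_j)-\beta(h_j)=h_j^*\beta(g)=O(e^{-j})
\]
in every $C^r$ norm on compact subsets of $C\setminus\{y\}$. Hence $\beta(h_j)$ converges to a smooth form $u(x,y)\,dx$ on $C\setminus\{y\}$, and every sequence conical at $y$ gives the same limit. By (R2), $u(x,y)$ is locally Lipschitz in $y$, locally uniformly off the diagonal. Applying the cocycle identity to $h_jg$, where $(h_j)$ is now a ray to $gy$, we get
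\begin{equation}\label{primitive}
u(x,y)\,dx=u(gx,gy)\,g'(x)\,dx+\beta(g).
\end{equation}

Differentiate \eqref{primitive} in $y$. Since $|gx-gy|^2=g'(x)g'(y)|x-y|^2$, the measurable function $|x-y|^2\,\p_yu(x,y)$ is $H$-invariant. The action of $H$ on $C\times C$ is ergodic \cite{Ho}, so this function is almost everywhere constant.

For the cocycle $d\log|h'|$ we have $u=-2\p_x\log|x-y|$, and the constant is $-2$. After subtracting a multiple of this cocycle from $\beta$, we may thus assume that $\p_yu=0$ almost everywhere. As $u$ is continuous and locally Lipschitz in $y$, it does not depend on $y\in C\setminus\{x\}$. It therefore defines a smooth form on all of $C$, and \eqref{primitive} proves (1).

For (2), apply (1) to obtain $db(h)=\alpha\,d\log|h'|+u-h^*u$. Taking $h$ to be a reflection and integrating over $C$ gives $2\int u=0$, so $u=df$. Then $b(h)-\alpha\log|h'|-f+f\circ h$ is constant on $C$ and defines a homomorphism $H\to\R$. This vanishes because $H$ is generated by involutions.
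\end{proof}

\section{From multipliers to two-jets}\label{sec:jets}

From here through Section \ref{sec:gluing}, $\rho$ is a maximal polarized action on $N$. For $T\in\T$ we use Theorem \ref{ghys} to identify $C_T$ with $C$ and $H_T$ with a lattice in $G$.

\subsection{The normal bundle}
Let $s$ be a generator of $H_T$ and set $E=T\cup\{s\}$. At $p_E$ the normal space to $C_T$ is $\bigoplus_{k\in T}\ell_k$. Hence the normal bundle splits into $H_T$-invariant line bundles $L_k$, $k\in T$, where $k$ acts on $L_k$ by $-1$ and the other elements of $T$ act trivially.

The reflection $s$ acts trivially on the fibers of $L_k$ over both $p_E$ and $q_E$. A nonvanishing section of $L_k$ over one arc from $p_E$ to $q_E$ therefore extends by $s$ to the whole circle. So $L_k$ is trivial, and $s$ preserves its orientations. As $s$ was arbitrary, all of $H_T$ preserves them.

A $W_T$-equivariant tubular neighborhood now gives coordinates $(x,t)\in C\times\R^{n-1}$ in which $W_T=F$ acts by sign changes. Each $h\in H_T$ commutes with $F$, so its Taylor expansion has the form
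\begin{equation}\label{taylor}
\rho(h)(x,t)=\Big(hx+\sum_k b_k(h,x)\,t_k^2,\ \big(a_k(h,x)\,t_k\big)_{k\in T}\Big)+O(|t|^3),
\end{equation}
with $a_k>0$. The function $\log a_k$ is a cocycle. By Lemma \ref{cocycle}(2), after replacing $t_k$ by $e^{f_k(x)}t_k$ for a suitable $f_k$, we have
\[
a_k(h,x)=|h'(x)|^{\alpha(T,k)}
\]
for a constant $\alpha(T,k)$.

\begin{lem}\label{exponent}
We have $\alpha(T,i)=1$ for all $T\in\T$ and $i\in T$.
\end{lem}

\begin{proof}
Write $T=R\cup\{i\}$, and extend $T$ to a simplex $R\cup\{i,j,k\}$ with $n+1$ vertices. Put $\alpha_m=\alpha(R\cup\{m\},m)$ for $m\in\{i,j,k\}$.

Let $E=R\cup\{i,j\}$. At $p_E$ the circle $C_{R\cup\{i\}}$ is tangent to $\ell_j$, and the fiber of its normal line bundle $L_i$ is $\ell_i$. For $C_{R\cup\{j\}}$ the roles of the two lines are exchanged. Thus
\[
\alpha_i=\frac{\log\la_{E,i}}{\log\la_{E,j}},\qquad \alpha_j=\frac{\log\la_{E,j}}{\log\la_{E,i}}.
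\]
These numbers are positive because $\rho$ is polarized, and $\alpha_i\alpha_j=1$. In the same way $\alpha_j\alpha_k=\alpha_k\alpha_i=1$. Hence $\alpha_i^2=1$, and so $\alpha_i=1$.
\end{proof}

In particular $\la_{E,k}$ does not depend on $k$. This proves Theorem \ref{core}(1).

\begin{rem}
A single circle does not suffice for Lemma \ref{exponent}. Take the set of $(S,t)\in\R^{2,1}\times\R$ with $S$ future pointing and $\langle S,S\rangle+t^4=0$, and identify $(S,t)$ with $(r^2S,rt)$ for $r>0$. This gives a smooth action of $G\times\Z/2$ on $S^2$. It is topologically conjugate to the M\"obius action by $t\mapsto t|t|$, but its exponent is $\frac12$.
\end{rem}

\subsection{The second order term}

\begin{prop}\label{jets}
For each $T\in\T$ there are a diagonal form $Q=Q_T$ and $F$-equivariant coordinates $(x,t)$ near $C_T$ in which, for every $h\in H_T$,
\[
\rho(h)(x,t)=\rho_Q(h)(x,t)+O(|t|^3).
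\]
\end{prop}

\begin{proof}
By Lemma \ref{exponent} we have $a_k(h,x)=|h'(x)|$. Composing two expansions \eqref{taylor} gives
\[
b_k(gh,x)=g'(hx)\,b_k(h,x)+b_k(g,hx)\,h'(x)^2.
\]
This says that $\beta_k(h)=(b_k(h,x)/h'(x))\,dx$ is a cocycle of $1$-forms. By Lemma \ref{cocycle}(1),
\[
\beta_k(h)=c_k\,d\log|h'|+u_k\,dx-h^*(u_k\,dx).
\]
Replacing the coordinate $x$ by $x+\sum u_k(x)t_k^2$ adds $h^*(u_k\,dx)-u_k\,dx$ to $\beta_k(h)$ and leaves $a_k$ unchanged. In the new coordinates $b_k(h,x)=c_kh''(x)$. By Lemma \ref{model jet} we may take $Q(t)=-2\sum c_kt_k^2$.
\end{proof}

\section{From two-jets to a global conjugacy}\label{sec:conjugacy}

We fix $T\in\T$ and write $H=H_T$, $Q=Q_T$ and $\rho_0=\rho_Q$. Using Proposition \ref{jets}, we identify neighborhoods of $C$ in $N$ and in $\M_Q$, and we give them the metric $dx^2+|dt|^2$.

\subsection{The germ}

\begin{prop}\label{germ}
There is a germ along $C$ of an $F$-equivariant smooth diffeomorphism $\Phi$, equal to the identity on $C$, such that $\Phi\circ\rho_0(h)=\rho(h)\circ\Phi$ as germs along $C$ for every $h\in H$.
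\end{prop}

\begin{proof}
Fix $r\in(0,2)$. Let $(h_j)$ be a ray to $y$, let $|x-y|\ge r$, and put $\mu_j=|h_j'(x)|$. By (R1), $\mu_j$ is comparable to $e^{-j}$. Constants below depend on $r$, but not on $x$, $y$ or the ray.

\emph{Step 1: distortion.} We claim that there is $\delta>0$ such that, for all $j$,
\begin{itemize}
\item $\rho_0(h_j)$ is $2\mu_j$-Lipschitz on the ball $B(x,\delta)$, and
\item $\rho(h_j)^{-1}$ is $2\mu_j^{-1}$-Lipschitz on the ball $B(h_jx,\delta\mu_j)$.
\end{itemize}
For either action, the derivative of $s\in\Sigma$ at a point $w\in C$ is a similarity of ratio $|s'(w)|$. At a small distance $d$ from $w$ its norm is at most $|s'(w)|(1+Kd)$, for a uniform constant $K$. Choose $\delta$ so small that the balls $B(h_ix,2\delta\mu_i)$ lie where this bound holds and
\[
\prod_{i\ge0}(1+2K\delta\mu_i)\le2.
\]
Factor $h_j$ into the elements $h_{i+1}h_i^{-1}$ of $\Sigma$. Induct upward on $i$ for the first claim and downward for the second. In both cases the $i$th intermediate image lies in $B(h_ix,2\delta\mu_i)$, and multiplying the derivative bounds proves the claim.

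\emph{Step 2: convergence.} For $z=(x,t)$ with $|t|$ small, put
\[
\Theta_h(z)=\rho(h)^{-1}\rho_0(h)z
\]
whenever $\rho_0(h)z$ lies in the coordinate neighborhood. The point $z_j=\rho_0(h_j)z$ is within $2\mu_j|t|$ of $h_jx\in C$. For $g\in\Sigma'$, Proposition \ref{jets} gives
\[
d\big(\rho(g)^{-1}\rho_0(g)z_j,\ z_j\big)=O(\mu_j^3|t|^3).
\]
For $|t|$ small, both of these points lie in $B(h_jx,\delta\mu_j)$. Applying $\rho(h_j)^{-1}$, we obtain
\begin{equation}\label{square}
d\big(\Theta_{gh_j}(z),\Theta_{h_j}(z)\big)=O(e^{-2j}|t|^3).
\end{equation}
Therefore $\Theta_{h_j}(z)$ converges to a point $\Phi_y(z)$ at distance $O(|t|^3)$ from $z$. For $g$ in any other finite set, \eqref{square} holds once $j$ is large. So $\Theta_{g_j}(z)\to\Phi_y(z)$ for every sequence $(g_j)$ conical at $y$.

\emph{Step 3: independence of $y$.} By (R2) and \eqref{square}, if $|x-y|$ and $|x-\tilde y|$ are at least $r$, then
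\[
d\big(\Phi_y(z),\Phi_{\tilde y}(z)\big)=O(|y-\tilde y|^2).
\]
A function on an interval with this modulus of continuity is constant. Thus $\Phi_y(z)$ is the same for all $y$ in the arc $\{|x-y|\ge r\}$. Each such arc contains the antipode of $x$. So the common value $\Phi(z)$ defines a germ along $C$ that does not depend on $r$. It is $F$-equivariant and fixes $C$ pointwise.

Let $g\in H$, let $y$ be the antipode of $x$, and let $(h_j)$ be a ray to $gy$. Then
\[
\Theta_{h_j}(\rho_0(g)z)=\rho(g)\,\Theta_{h_jg}(z),
\]
and $(h_jg)$ is conical at $y$. Passing to the limit gives $\Phi(\rho_0(g)z)=\rho(g)\Phi(z)$ for $|t|$ small, depending on $g$.

\emph{Step 4: smoothness.} Given $x\in C$, choose an orientation-preserving hyperbolic $\gamma\in H$ whose repelling point is not $x$. At its attracting point $p$, the maps $\rho(\gamma)$ and $\rho_0(\gamma)$ have the same scalar derivative $\la$. Let $\kappa$ and $\kappa_0$ be their linearizing charts. Both basins contain a neighborhood of $x$. For $z$ near $x$ we have $\Phi(z)=\lim\Theta_{\gamma^j}(z)$, and hence
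\[
\kappa(\Phi(z))=\lim_{j\to\infty}\la^{-j}\,\kappa\circ\kappa_0^{-1}\big(\la^j\kappa_0(z)\big)=\kappa_0(z).
\]
So $\Phi=\kappa^{-1}\circ\kappa_0$ is a smooth local diffeomorphism near $x$. Since $\Phi$ is the identity on the compact set $C$, it embeds a neighborhood of $C$.
\end{proof}

\subsection{Extension to the model}

\begin{proof}[Proof of Theorem \ref{core}(2)]
The sets
\[
U_R=\{[S,t]\in\M_Q:\ -\langle S,o\rangle>R|t|\}
\]
form a basis of $F$-invariant neighborhoods of $C$ as $R\to\infty$. Choose $R$ so large that $\Phi$ embeds $U_R$, that $|Q(t)|\le R^2|t|^2$ for all $t$, and that
\begin{equation}\label{generators}
\Phi(sz)=\rho(s)\Phi(z)\qquad(z\in U_R,\ s\in\Sigma).
\end{equation}
Put $R'=e^{2D}R$.

Fix $z=[S,t]\in\M_Q$, and define $\varphi(w)=-\langle S,w\rangle$ for $w\in\HH^2$. Then $hz\in U_R$ if and only if $\varphi(h^{-1}o)>R|t|$. Consider the set $\Omega=\{\varphi>R'|t|\}$. It is all of $\HH^2$, or the complement of a closed disc, or the complement of a closed horodisc, or one side of a curve equidistant from a geodesic. In each case it is connected and contains arbitrarily large discs, so it meets $Ho$.

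On the set $\{\varphi>R|t|\}$ we have
\[
|\nabla\varphi|^2=\varphi^2+\langle S,S\rangle=\varphi^2-Q(t)\le2\varphi^2.
\]
Hence the closed $D$-neighborhood of $\Omega$ lies in $\{\varphi>R|t|\}$.

Define
\[
\Phi_T(z)=\rho(h)^{-1}\Phi(hz),
\]
where $h\in H$ is any element with $hz\in U_{R'}$. To see that the choice of $h$ does not matter, take two such elements and join the corresponding points of $Ho$ by a path in $\Omega$. Subdivide the path into steps of length at most $1$, and replace each intermediate point by an orbit point $g_i^{-1}o$ within distance $D$. This joins the two elements by a chain with $g_iz\in U_R$ and $g_{i+1}g_i^{-1}\in\Sigma$. By \eqref{generators}, the point $\rho(g_i)^{-1}\Phi(g_iz)$ does not depend on $i$.

The same $h$ may be used on a neighborhood of $z$, so $\Phi_T$ is a local diffeomorphism. It is $(H\times F)$-equivariant by construction. Finally, $\Phi$ embeds $U_{R'}$ and is the identity on $C$. Hence $\Phi_T(z)\in C_T$ if and only if $z\in C$.
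\end{proof}

\section{Matching the circles}\label{sec:gluing}

We now prove the remaining parts of Theorem \ref{core}.

\begin{proof}[Proof of (3)]
By equivariance, $\Phi_T$ maps the basins of $\gamma_E^{\pm1}$ in the model into the corresponding basins in $N$. Read in the linearizing charts, it commutes with a scalar contraction, so it is a linear isomorphism on each basin. It is $F$-equivariant, so it takes the coordinate axes to the lines $\ell_k$, with the $\zeta$-axis going to the tangent line of $C_T$. Using these two isomorphisms as coordinates, $\Psi_E$ restricts to the transition map \eqref{inversion} of the model.
\end{proof}

\begin{proof}[Proof of (4)]
Suppose that the coefficient of $t_k^2$ in $Q_T$ is zero. Choose $E\in\E$ containing $T$, and use the coordinates of (3). The chart $\kappa_{p_E}$ linearizes $W_E$, so $\kappa_{p_E}^{-1}$ maps the $t_k$-axis into $C_{E\setminus k}$. Every point of that circle other than $p_E$ converges to $q_E$ under $\rho(\gamma_E)^{-1}$. Hence $\Psi_E$ is defined and continuous near $(0,e_k)$, where $e_k$ is the $k$th basis vector of $\R^{n-1}$. But for $\zeta\ne0$ we have
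\[
\Psi_E(\zeta,e_k)=\zeta^{-2}(\zeta,e_k),
\]
which is unbounded as $\zeta\to0$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of (5)]
If $Q_T$ is positive definite, then $\M_{Q_T}=S^n$ is compact, and $\Phi_T$ is a covering map of $N$. Each point of $C_T$ has exactly one preimage, so $\Phi_T$ is a diffeomorphism. Let $\mathfrak c_T$ be the image of the round conformal structure. It is invariant under $H_T\times W_T$.

Let $T,T'\in\T$ lie in a common $E\in\E$. The basin of $p_E$ is $N\setminus\{q_E\}$, and by Section \ref{models} the chart $\kappa_{p_E}$ is a stereographic projection for both structures. In this chart $\mathfrak c_T$ and $\mathfrak c_{T'}$ are the conformal classes of constant positive definite quadratic forms $P$ and $P'$. By (3) there are invertible linear maps $A,A'$ such that
\[
\frac{Av}{P(v)}=\Psi_E(v)=\frac{A'v}{P'(v)}\qquad(v\ne0).
\]
Thus $A^{-1}A'$ preserves every line and is a scalar. It follows that $P'$ is a multiple of $P$. So $\mathfrak c_T=\mathfrak c_{T'}$ on $N\setminus\{q_E\}$, and hence on $N$.

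By property (d) of Section \ref{coxeter}, all the structures $\mathfrak c_T$ coincide. Every generator of $W$ lies in some $W_T$, so $W$ preserves this common structure. Conformal diffeomorphisms of the round sphere are M\"obius transformations, and this completes the proof.
\end{proof}

\section{A boundary that cannot be smoothed}\label{sec:example}

The example is a Coxeter analogue of the branched covers of Gromov and Thurston \cite{GT}. Let $L$ be the boundary complex of the $600$-cell, which is dual to the $120$-cell. It is a flag triangulation of $S^3$ with no induced $4$-cycle, and the link of every edge is a $5$-cycle. Fix an edge $\{a,b\}$. Let $W'$ be the Coxeter group obtained from the right-angled group of $L$ by replacing the relation $(ab)^2=1$ with $(ab)^3=1$.

The nerve of $W'$ is still $L$. Every infinite special subgroup contains two nonadjacent generators. So $W'$ has no irreducible affine special subgroup of rank at least $3$, and no two commuting infinite special subgroups. It is therefore hyperbolic by Moussong's criterion \cite[Section 12.6]{Da}. Since $L$ is a PL sphere, $\p W'$ is homeomorphic to $S^3$ \cite{DJ}. The action on $\p W'$ is effective, because an infinite irreducible Coxeter group has no nontrivial finite normal subgroup.

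Let $W$ be the kernel of the retraction $W'\to\langle a,b\rangle$ that kills the other generators. It has index $6$ and is generated by reflections, so it is a Coxeter group \cite{Dy}. Each of its finite subgroups is conjugate in $W'$ into the intersection of $W$ with a finite special subgroup. These intersections are elementary abelian $2$-groups, so $W$ is right-angled.

\begin{proof}[Proof of Corollary \ref{nonsmoothable}]
Suppose that the boundary action of $W$ can be smoothed. By Theorem \ref{main}, it is conjugate to the action of a cocompact lattice in $\Isom(\HH^4)$. Since $W'$ normalizes $W$, Mostow rigidity shows that $W'$ also acts as a cocompact lattice. The fixed set of each Coxeter generator separates $\p W'$, so the generators act as reflections.

Any two Coxeter generating sets of such a group are conjugate \cite{CD}. Hence there is a compact polytope in $\HH^4$, combinatorially a $120$-cell, whose facets $a$ and $b$ meet at angle $\pi/3$ and whose other dihedral angles are right.

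Every facet that is not in the link of $\{a,b\}$ is a right-angled dodecahedron. This includes $a$ and $b$ themselves. Such a dodecahedron is regular by Mostow rigidity, so its edges have the side length $l$ of the regular right-angled pentagon.

Let $c_1,c_2$ be adjacent vertices in the link of $\{a,b\}$, and consider the pentagon in which the corresponding facets meet. It has angle $\pi/3$ at the vertex $a\cap b\cap c_1\cap c_2$, and right angles at its other four vertices. Each of its sides lies in a third facet adjacent to both $c_1$ and $c_2$. That facet is not in the link of $\{a,b\}$, because this link is a $5$-cycle. So every side of the pentagon has length $l$.

The three sides between the four right angles determine the lines containing the remaining two sides. The pentagon is therefore the regular right-angled pentagon, which contradicts the angle $\pi/3$.
\end{proof}

\end{document}
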